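\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Generic smooth chains of oscillators are ergodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{question}{Question}

\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\TT{\mathbb T}
\newcommand\EE{\mathbb E}
\newcommand\cB{\mathcal B}
\newcommand\cI{\mathcal I}
\newcommand\cJ{\mathcal J}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\one{\mathbf 1}

\begin{document}

\begin{abstract}
We prove a generic ergodic hypothesis in the $C^\infty$ topology. An infinite chain of oscillators is coupled by a translation-invariant Hamiltonian interaction that vanishes at large amplitudes and decays with distance at any prescribed fast rate. For a $C^\infty$-generic such interaction, the Gibbs state is ergodic and weakly mixing under the time evolution, at every temperature. The same holds for $C^r$-generic nearest-neighbor interactions if each site carries at least $2r+2$ oscillators.

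The proof turns rare groups of very energetic oscillators into deterministic substitutes for a heat bath.
\end{abstract}

\maketitle

\section*{Introduction}

A flow $(F^t)$ preserving a probability measure $\mu$ is \emph{ergodic} if, for each $\varphi\in L^1(\mu)$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\varphi(F^tx)\,dt=\int\varphi\,d\mu\qquad\text{for $\mu$-almost every }x .
\]
The ergodic hypothesis predicts this behavior for a typical mechanical system in equilibrium. Oxtoby and Ulam \cite{OU} confirmed it for generic volume-preserving homeomorphisms. For diffeomorphisms, the program that Ma\~n\'e began in 1983 led to the following result.

\begin{theorem}[Avila--Crovisier--Wilkinson \cite{ACW}]\label{t=ACW}
A $C^1$-generic symplectomorphism of a closed connected manifold either has zero metric entropy, or is partially hyperbolic and ergodic.
\end{theorem}

For volume-preserving maps, the zero entropy case has since been settled.

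\begin{theorem}[Tang--Li \cite{TL}]\label{t=TL}
A $C^1$-generic volume-preserving diffeomorphism of a closed connected manifold of dimension at least two is ergodic.
\end{theorem}

Both proofs rely on the coarseness of the $C^1$ topology. For smooth Hamiltonians with finitely many degrees of freedom the hypothesis is false, since KAM tori fill a set of positive measure and survive perturbation; see Markus and Meyer \cite{MM}. The usual reply is that statistical mechanics concerns infinite systems, where the tori should become negligible. We show that this reply is correct, in the sense of Baire category, for chains of oscillators with short-range interactions.

\subsection*{Ergodicity of infinite chains}
Fix $m\ge1$. Each site $i\in\ZZ$ carries $m$ oscillators, with state $x_i\in\RR^{2m}$ and energy $e(x_i)=|x_i|^2/2$. An \emph{interaction} is a sequence $\Phi=(\Phi_\ell)_{\ell\ge1}$ of functions $\Phi_\ell\colon(\RR^{2m})^\ell\to\RR$. It defines the formal Hamiltonian
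\[
\sum_{i\in\ZZ}e(x_i)+\sum_{\ell\ge1}\sum_{i\in\ZZ}\Phi_\ell(x_i,\dots,x_{i+\ell-1}).
\]
Fix weights $w_\ell\ge3^\ell$, growing as fast as one wishes, and put
\[
\|\Phi\|_r=\sum_\ell w_\ell\|\Phi_\ell\|_{C^r},
\]
where the $C^r$ norms are uniform on the whole space. We use two spaces of interactions.
\begin{itemize}
\item[--] The Fr\'echet space $\cI^\infty$ consists of the smooth interactions with $\|\Phi\|_r<\infty$ for all $r$, such that each $\Phi_\ell$ tends to zero at infinity with all its derivatives.
\item[--] The Banach space $\cN^r$ consists of the $C^r$ nearest-neighbor interactions ($\Phi_\ell=0$ for $\ell\ge3$) that tend to zero at infinity with their derivatives up to order $r$.
\end{itemize}
If $\|\Phi\|_2<\infty$, Hamilton's equations define a flow $F^t_\Phi$ on $(\RR^{2m})^\ZZ$. For each inverse temperature $\beta>0$ there is a unique Gibbs state $\mu_{\beta,\Phi}$, and the flow preserves it (Lemma~\ref{l=basic}).

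\begin{thmA}
Let $m\ge1$. For $\Phi$ in a dense $G_\delta$ subset of $\cI^\infty$, the flow $F^t_\Phi$ is ergodic and weakly mixing with respect to $\mu_{\beta,\Phi}$ for every $\beta>0$.
\end{thmA}

\begin{thmB}
Let $r\ge2$ be an integer and let $m\ge2r+2$. Then the same conclusion holds on a dense $G_\delta$ subset of $\cN^r$.
\end{thmB}

Theorem A has no counterpart in finite volume. Suppose that $\Phi_1$ is an integrable term with nondegenerate twist and that the other terms vanish. For all nearby interactions, a chain of any given finite length $\ge2$ has KAM tori of positive measure.

Infinite chains can also have invariant tori \cite{FSW}. The classical infinite systems known to be ergodic are special ones, such as the ideal gas \cite{VS} and harmonic crystals \cite{LL}. For anharmonic chains, ergodicity has typically been obtained by adding noise \cite{FFL} or external reservoirs \cite{EPR}. The chains in Theorems A and B are autonomous, isolated and translation invariant, and their interactions need not be small.

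\subsection*{Clocks and the perturbation theorem}
Let $\Pi_{\beta,\Phi}$ be the conditional expectation, under $\mu=\mu_{\beta,\Phi}$, onto the invariant $\sigma$-algebra of $F^t_\Phi$. A function is \emph{local} if it depends on finitely many sites. For a bounded, Lipschitz, local $\varphi$, put
\[
V_\varphi(\beta,\Phi)=\|\Pi_{\beta,\Phi}\varphi-\mu(\varphi)\|_{L^1(\mu)}.
\]
An interaction is \emph{elementary} if it has finitely many nonzero terms, each smooth and compactly supported. Elementary interactions are dense in $\cI^\infty$, and the nearest-neighbor ones are dense in $\cN^r$.

\begin{thmC}
Let $\Phi^0$ be elementary, let $\varphi$ be a local Lipschitz function with $|\varphi|\le1$, and let $\cB\subset(0,\infty)$ be a compact interval. For every integer $r\ge2$ and every $\delta>0$ there is $\Phi\in\cI^\infty$ such that
\[
\|\Phi-\Phi^0\|_r<\delta\qquad\text{and}\qquad V_\varphi(\beta,\Phi)<\delta\quad\text{for all }\beta\in\cB .
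\]
If $\Phi^0\in\cN^r$ and $m\ge2r+2$, then $\Phi$ can be taken in $\cN^r$.
\end{thmC}

\begin{proof}[Proof of Theorems A and B]
The function $V_\varphi$ is upper semicontinuous (Lemma~\ref{l=basic}). Hence the set of $\Phi$ such that $V_\varphi(\beta,\Phi)<1/j$ for all $\beta\in[1/j,j]$ is open. It is dense by Theorem C. Intersect these sets over $j\ge1$, and over a countable family of $\varphi$ whose span is dense in $L^1(\mu)$ for every Borel probability $\mu$. For $\Phi$ in the resulting dense $G_\delta$ set, all the Gibbs states are ergodic.

Weak mixing now follows from translation invariance. The shift commutes with the flow, and the eigenvalues of an ergodic flow are simple. So each eigenfunction of the flow is an eigenfunction of the shift. The Gibbs state has trivial tail, so the shift is mixing and the eigenfunction is constant.
\end{proof}

Weak mixing has the following standard consequences.

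\begin{corD}
Let $\Phi$ be as in Theorem A or B, and let $\beta>0$. Every measurable integral of motion is $\mu_{\beta,\Phi}$-almost everywhere constant. If a probability measure $\nu$ is absolutely continuous with respect to $\mu_{\beta,\Phi}$, then $(F^t_\Phi)_*\nu$ converges weakly to $\mu_{\beta,\Phi}$ along a set of times of density one.
\end{corD}

The difficulty in Theorem C is that nothing is known about the dynamics of $\Phi^0$ at ordinary energies. We use instead groups of $D$ oscillators so energetic that $\Phi^0$ does not act on them. We call them \emph{clocks}. They occur with a small positive density, and they cut the chain into long finite segments.

After a slight detuning, the angles of a clock move along a closed curve of length about $N^{D-1}$, whose strands are at distance about $1/N$ from each other. Along this curve we can store any sequence of $N^{D-1}$ pulses of size $\varepsilon$, at a $C^r$ cost of order $\varepsilon N^r$. Random pulses stir the adjacent segment once their number is much larger than $\varepsilon^{-2}$. These two requirements are compatible when $D-1>2r$. Since $N$ is chosen last, neither the length of the segments nor the weights $w_\ell$ matter.

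Several ingredients come from earlier work. Tang and Li \cite{TL} compare a randomly chosen deterministic perturbation with a Markov chain, and estimate an Abel average through its Dirichlet form. Long periodic orbits of torus translations are the basic tool of Anosov and Katok \cite{AK}. We also use the martingale decomposition of Kipnis and Varadhan \cite{KV}. In the nearest-neighbor case, noise is carried along the chain by commutators, as in \cite{EPR}. The idea that rare regions thermalize a chain appears heuristically in the physics literature; see \cite{Ba}.

\subsection*{Discussion about the hypotheses}
The decay of the interaction at large amplitudes is essential to the proof, and the perturbations depend on momenta as well as positions. So the results do not cover the Fermi--Pasta--Ulam chain, nor any other individual chain. They also leave open the direct extension of Theorems~\ref{t=ACW} and~\ref{t=TL} to higher regularity, where no clocks are available.

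\begin{question}
Fix $r\ge2$. Is a $C^r$-generic symplectomorphism of a closed connected manifold of sufficiently large dimension ergodic?
\end{question}

\section{Notation and outline of the proof of Theorem C}

\subsection{Flows and Gibbs states}
Let $\gamma_\beta$ be the Gaussian probability on $\RR^{2m}$ with density proportional to $\exp(-\beta e)$. A probability on $(\RR^{2m})^\ZZ$ is a \emph{Gibbs state} if the following holds for each finite $\Lambda\subset\ZZ$. Given the sites outside $\Lambda$, the sites in $\Lambda$ have density proportional to $\exp(-\beta\Sigma_\Lambda)$ with respect to $\gamma_\beta^\Lambda$, where $\Sigma_\Lambda$ is the sum of the interaction terms that meet $\Lambda$.

These conditional densities are Lipschitz, bounded, and bounded away from zero. For fixed $\Lambda$, the bounds are uniform when $\beta$ and $\|\Phi\|_2$ are bounded. The next lemma is standard; see \cite{Ge,LLL}.

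\begin{lemma}\label{l=basic}
On the set of pairs $(\beta,\Phi)$ with $\|\Phi\|_2<\infty$, topologized by this norm, the following hold.
\begin{enumerate}
\item The flow $F^t_\Phi$ is defined for all initial conditions.
\item The Gibbs state $\mu_{\beta,\Phi}$ exists and is unique. It has trivial tail, and it is invariant under the shift and the flow.
\item Its marginal on each finite set of sites is continuous in total variation as a function of $(\beta,\Phi)$.
\item $V_\varphi$ is upper semicontinuous.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d(x,x')=\sup_i2^{-|i|}\min(|x_i-x_i'|,1)$. The harmonic flow is an isometry of $d$. The interaction forces are uniformly bounded, and they are Lipschitz for $d$ because $w_\ell\ge3^\ell$. Picard iteration and Gronwall's inequality give (1). They also show that $F^t_\Phi(x)$ is Lipschitz in $(x,\Phi)$ for bounded $t$ and $\|\Phi\|_2$. Moreover $F^t_\Phi$ is the uniform limit, as $M\to\infty$, of the truncated flows that retain only the interaction terms contained in $[-M,M]$.

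In one dimension there is at most one Gibbs state when $\sum\ell\|\Phi_\ell\|_{C^0}<\infty$, and a unique Gibbs state is shift invariant with trivial tail \cite[Theorems 8.39 and 7.7]{Ge}.

Consider either the Gibbs states of the truncated systems, or Gibbs states for a sequence of parameters converging to $(\beta,\Phi)$. On each finite set of sites, their densities with respect to the Gaussian are uniformly bounded and uniformly Lipschitz. So every subsequence has a further subsequence that converges in total variation on all finite sets. The conditional densities converge uniformly, and they are uniform limits of local functions, so the limit is a Gibbs state for $(\beta,\Phi)$. This gives existence and (3). Each truncated flow preserves its own Gibbs state, and invariance passes to the limit. This completes (2).

Finally, by the mean ergodic theorem, $V_\varphi$ is the infimum over $T>0$ of
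\[
\Big\|\frac1T\int_0^T\varphi\circ F^t_\Phi\,dt-\mu_{\beta,\Phi}(\varphi)\Big\|_{L^1(\mu_{\beta,\Phi})}.
\]
A bounded $d$-Lipschitz function is a uniform limit of local functions. So each of these quantities is continuous, and (4) follows.
\end{proof}

\subsection{Clocks}
From now on $\Phi^0,\varphi,\cB,r$ are as in Theorem C. We treat its two assertions together, and call them the \emph{general case} and the \emph{nearest-neighbor case}. Put $k=2r+2$ in the first case and $k=1$ in the second. In both cases
\[
D:=km\ge2r+2 .
\]
Fix $R>0$ such that every site has energy less than $R$ on the support of each $\Phi^0_\ell$.

A block of $k$ consecutive sites contains $D$ oscillators. Let $(I_j,\theta_j)$, $0\le j<D$, be their action-angle coordinates, listed site by site, with $\theta_j\in\TT=\RR/2\pi\ZZ$. Put
\[
J=\sum_{j=0}^{D-1}I_j,\qquad I=(I_1,\dots,I_{D-1}),\qquad\vartheta=(\theta_j-\theta_0)_{1\le j<D}.
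\]
The pairs $(J,\theta_0)$ and $(I,\vartheta)$ form canonical coordinates, and $J$ is the harmonic energy of the block.

Given $A>R+2D$, let $(J^*,I^*)$ correspond to the actions $I_j=(j+1)A$. For $0<\sigma\le1$ define the compact sets
\[
B_\sigma=\{|J-J^*|\le\sigma,\ |I-I^*|_\infty\le\sigma\}\subset(\RR^{2m})^k,\qquad B=B_1 .
\]
A configuration has a \emph{clock at $i$} if $(x_i,\dots,x_{i+k-1})\in B$. On $B$, each $I_j$ is within $D$ of $(j+1)A$. This has two consequences:
\begin{itemize}
\item[--] each site of a clock has energy at least $A-D>R$;
\item[--] distinct clocks never overlap.
\end{itemize}

\subsection{Segments}
Let $\Omega_L\subset(\RR^{2m})^L$ be the open set of configurations of $L$ sites that contain no clock. Let $G_{a,L}$ be the event that there are clocks at $a-k$ and at $a+L$, and that the \emph{segment}
\[
z=(z_1,\dots,z_L)=(x_a,\dots,x_{a+L-1})
\]
belongs to $\Omega_L$. Let $K_L(z)$ be the sum of the energies $e(z_i)$ and of the terms of $\Phi^0$ contained in the segment. On $G_{a,L}$ we put
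\[
E=J+K_L(z),
\]
where $J$ refers to the left clock. Outside a null set, $(E,z)$ belongs to the open set
\[
W_L=\{(E,z)\in\RR\times\Omega_L:\ |E-K_L(z)-J^*|<1\}.
\]
A \emph{divergence} on $W_L$ is a function $\eta=\operatorname{div}_z\xi$ with $\xi\in C^\infty_c(W_L,\RR^{2mL})$. We extend it by zero outside $W_L$.

A \emph{segment divergence} is a bounded local function of the form
\begin{equation}\label{e=Theta}
\Theta=\sum_{(a,L)\in\cS}\one_{G_{a,L}}\,\eta_{a,L}(E,z),
\end{equation}
for some value of $A$, some finite set $\cS$, and divergences $\eta_{a,L}$ on $W_L$.

\subsection{Two propositions}
The first proposition is a form of the equivalence of ensembles. It involves no dynamics.

\begin{proposition}[Observables are almost divergences]\label{p=static}
For every $\delta>0$ there is a segment divergence $\Theta$ such that, for all $\beta\in\cB$,
\[
\|\varphi-\mu_{\beta,\Phi^0}(\varphi)-\Theta\|_{L^1(\mu_{\beta,\Phi^0})}<\delta .
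\]
\end{proposition}

\begin{proposition}[Clocks stir the segments]\label{p=stir}
Let $\Theta$ be a segment divergence and let $\delta>0$. There are interactions $\Phi\in\cI^\infty$, with $\|\Phi-\Phi^0\|_r$ arbitrarily small, such that for all $\beta\in\cB$,
\[
\|\Pi_{\beta,\Phi}\Theta\|_{L^1(\mu_{\beta,\Phi})}<\delta .
\]
In the nearest-neighbor case they belong to $\cN^r$.
\end{proposition}

\subsection{Proof of Theorem C from Propositions~\ref{p=static} and~\ref{p=stir}}
Take $\Theta$ from Proposition~\ref{p=static} and then $\Phi$ from Proposition~\ref{p=stir}, both with $\delta/3$ in place of $\delta$. Write $\mu=\mu_{\beta,\Phi}$. Since $\Pi_{\beta,\Phi}$ is a contraction of $L^1(\mu)$,
\[
V_\varphi(\beta,\Phi)\le\|\varphi-\mu(\varphi)-\Theta\|_{L^1(\mu)}+\|\Pi_{\beta,\Phi}\Theta\|_{L^1(\mu)}.
\]
The functions $\varphi$ and $\Theta$ are bounded and local. By Lemma~\ref{l=basic}(3) and the compactness of $\cB$, the first term is less than $2\delta/3$ for all $\beta\in\cB$ once $\Phi$ is close enough to $\Phi^0$. The second term is less than $\delta/3$.\qed

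\section{Proof of Proposition~\ref{p=static}}

Write $\mu=\mu_{\beta,\Phi^0}$ and fix a small $\delta'>0$. All choices below are uniform in $\beta\in\cB$, and the constants in $O(\delta')$ are absolute.

\subsection{A window around the observable}
Choose $M$ such that $\varphi$ depends only on the sites in $[-M,M]$ and
\begin{equation}\label{e=tail}
\big\|\EE[\varphi\mid x_i,\ |i|>M]-\mu(\varphi)\big\|_{L^1(\mu)}<\delta'.
\end{equation}
This is possible because the left side decreases to zero with $M$, by tail triviality. It is continuous in $\beta$, so the convergence is uniform on $\cB$ by Dini's theorem.

Next choose $\rho>R+1$ such that, with probability at least $1-\delta'$,
\begin{equation}\label{e=low}
e(x_i)\le\rho\quad\text{for all }|i|\le M .
\end{equation}
Let $U$ be the sum of the energies $e(x_i)$, $|i|\le M$, and of the interaction terms that meet $[-M,M]$. There is a constant $C_1$ such that $|U|\le C_1$ whenever \eqref{e=low} holds.

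\subsection{Reservoirs}
Given $M'>M$, call a site $i\in(M,M']$ a \emph{reservoir} if $R<e(x_i)<R+1$. Let $s$ be the number of reservoirs, and let $S$ be the sum of $e(x_i)-R$ over them. Let $\cO$ be the $\sigma$-algebra that records:
\begin{itemize}
\item[--] which sites are reservoirs, and their directions $x_i/|x_i|$;
\item[--] the states of all the other sites outside $[-M,M]$.
\end{itemize}
Every interaction term containing a reservoir vanishes. So $U$ does not depend on the energies of the reservoirs. Given $\cO$, these energies are independent of each other and of the sites in $[-M,M]$. Each has density proportional to $u^{m-1}\exp(-\beta u)$ on $(R,R+1)$.

The conditional density $p_s$ of $S$ is therefore log-concave, with variance at least a constant times $s$. It follows that
\[
\sup p_s\le C s^{-1/2},\qquad\|p_s(\cdot-u)-p_s\|_{L^1}\le2C|u|s^{-1/2}.
\]
Given all the other sites, each site of $(M,M']$ is a reservoir with probability bounded below. Hence $s\to\infty$ in probability as $M'\to\infty$. Fix $M'$ so large that
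\begin{equation}\label{e=middle}
2C_1<S<s-2C_1
\end{equation}
holds with probability at least $1-\delta'$, and that $\EE\|p_s(\cdot-U)-p_s\|_{L^1}=O(\delta')$. (When $s=0$ we count this norm as $2$.)

\begin{lemma}\label{l=indep}
If $|\psi|\le1$ and $\psi$ is measurable with respect to $\cO$ and $U+S$, then $\int(\varphi-\mu(\varphi))\psi\,d\mu=O(\delta')$.
\end{lemma}

\begin{proof}
By \eqref{e=tail}, we may replace $\mu(\varphi)$ by $\EE[\varphi\mid\cO]$. Next replace the argument $U+S$ of $\psi$ by $S$. Conditioning on $\cO$ and on the sites in $[-M,M]$ shows that this changes the integral by at most $2\EE\|p_s(\cdot-U)-p_s\|_{L^1}$. The new integral is zero, since $S$ and $\varphi$ are independent given $\cO$.
\end{proof}

\subsection{Choice of the clocks}
Choose $A>\rho+2D$ so large that a clock meets $[-M,M']$ with probability less than $\delta'$. With $A$ fixed, any block is a clock with conditional probability bounded below. So there is a finite set $\cS$ of pairs $(a,L)$, each with $[-M,M']\subset[a,a+L-1]$, such that the disjoint union
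\[
G=\bigcup_{(a,L)\in\cS}G_{a,L}
\]
has probability at least $1-2\delta'$.

On $G_{a,L}$, the function $\varphi$ depends only on $z$. Let $\bar\varphi(E,z)$ be its Lebesgue average over the connected component of $z$ in the bounded open set $\{z':(E,z')\in W_L\}$. This is a Borel function, and it does not depend on $\beta$.

Given $G_{a,L}$, the pair $(E,z)$ has density proportional to $\exp(-\beta E)$ on $W_L$. Thus, on $G$, the function $\bar\varphi$ is the conditional expectation of $\varphi$ given $a$, $L$, $E$ and the component.

\begin{lemma}\label{l=micro}
$\int_G|\bar\varphi-\mu(\varphi)|\,d\mu=O(\delta')$.
\end{lemma}

\begin{proof}
Let $\psi$ be the sign of $\bar\varphi-\mu(\varphi)$ on $G$, and zero elsewhere. The integral in the statement equals $\int(\varphi-\mu(\varphi))\psi\,d\mu$.

Given $x$, define $x'$ as follows. Set $x_i'=0$ for $|i|\le M$, and rescale the reservoirs to a common energy in $(R,R+1)$ chosen so that $U+S$ is unchanged. Put $\psi'(x)=\psi(x')$, or $\psi'(x)=0$ if no such energy exists. Then $\psi'$ depends only on $\cO$ and $U+S$.

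Suppose that $x\in G$ satisfies \eqref{e=low} and \eqref{e=middle}. We join $x$ to $x'$ by a path. First equalize the energies of the reservoirs, keeping $S$ fixed. Then contract the sites in $[-M,M]$ linearly to zero, adjusting the common energy of the reservoirs to keep $U+S$ fixed. This is possible by \eqref{e=middle}, since $U$ varies by at most $2C_1$.

The sites that move always have energy at most $\rho<A-D$, so no clock appears. Both $J$ and $K_L$ are constant along the path. Hence $x$ and $x'$ have the same $a$, $L$, $E$ and component, and $\psi'(x)=\psi(x)$.

Thus $\psi=\psi'$ outside a set of probability $O(\delta')$. Lemma~\ref{l=indep}, applied to $\psi'$, finishes the proof.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{p=static}}
Let $\beta_0=\min\cB$, and give $W_L$ the finite measure $\lambda=\exp(-\beta_0E)\,dE\,dz$. Suppose that $u\in L^\infty(\lambda)$ annihilates all divergences. Then $\nabla_zu=0$ in the sense of distributions, so $u(E,\cdot)$ is locally constant for almost every $E$. Therefore $u$ annihilates $\varphi-\bar\varphi$. By the Hahn--Banach theorem, $\varphi-\bar\varphi$ is a limit of divergences in $L^1(\lambda)$.

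For $\beta\in\cB$, the law of $(E,z)$ on $G_{a,L}$ is at most a fixed multiple of $\lambda$. So we can choose divergences $\eta_{a,L}$ such that the function $\Theta$ in \eqref{e=Theta} satisfies
\[
\int_G|\varphi-\bar\varphi-\Theta|\,d\mu<\delta'\qquad\text{for all }\beta\in\cB .
\]
With Lemma~\ref{l=micro} and the bound $\mu(G)\ge1-2\delta'$, this gives $\|\varphi-\mu(\varphi)-\Theta\|_{L^1(\mu)}=O(\delta')$.\qed

\section{Proof of Proposition~\ref{p=stir}}

Fix $A$, $\cS$ and $\eta_{a,L}=\operatorname{div}_z\xi_{a,L}$ as in \eqref{e=Theta}. We will choose, in this order, a number $\sigma<1$ close to $1$, an interaction $\Psi$ close to $\Phi^0$, and a large integer $N$. Put
\[
\cJ=(J^*-\sigma,J^*+\sigma).
\]
We require that $E-K_L(z)\in\cJ$ on the support of each $\xi_{a,L}$.

\subsection{A nondegenerate coupling}
In the general case, let $\Psi=\Phi^0$. In the nearest-neighbor case a clock can act only on the adjacent site, and the following lemma lets its influence spread.

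\begin{lemma}\label{l=nondeg}
In the nearest-neighbor case there are interactions $\Psi\in\cN^r\cap\cI^\infty$, arbitrarily close to $\Phi^0$ and with $\Psi_1=\Phi_1^0$, such that:
\begin{enumerate}
\item $\Psi_2(x,x')$ vanishes with all its derivatives if $x\in B$ or $x'\in B$;
\item if $x,x'\notin B$, the vectors $\partial_x^\alpha\nabla_{x'}\Psi_2(x,x')$, $|\alpha|\ge1$, span $\RR^{2m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega\ge0$ be a Schwartz function on $\RR^{2m}$ whose zero set is exactly $B$. Put
\[
\Psi_2(x,x')=\Phi_2^0(x,x')+\omega(x)\omega(x')P(x,x'),
\]
where $P$ is a polynomial of degree at most $6m+1$. Then (1) holds.

At a point with $x,x'\notin B$, the $(6m+1)$-jet of $\Psi_2$ is a surjective affine function of $P$. The vectors in (2) with $|\alpha|\le6m$ form a matrix with $2m$ rows and at least $6m$ columns. The matrices of rank less than $2m$ form a finite union of submanifolds of codimension greater than $4m$, whereas $(x,x')$ ranges over a manifold of dimension $4m$. By parametric transversality, (2) holds for almost every $P$.
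\end{proof}

Let $\tilde K_L$ be defined like $K_L$, with $\Psi$ in place of $\Phi^0$. We take $\Psi$ so close to $\Phi^0$ that $E-\tilde K_L(z)\in\cJ$ on the support of each $\xi_{a,L}$.

\subsection{A long periodic orbit}
Put
\[
n=N^{D-1},\qquad v=(N^{-1},N^{-2},\dots,N^{-(D-1)}),\qquad\varepsilon=n^{-1/2}\log n .
\]
Since $D-1>2r$, as $N\to\infty$ we have
\begin{equation}\label{e=scales}
\varepsilon N^r\to0\qquad\text{and}\qquad n\varepsilon^2\to\infty .
\end{equation}

The vector $v$ has order $n$ modulo $\ZZ^{D-1}$. The fractional parts of $v,Nv,\dots,N^{D-2}v$ form a triangular basis of the lattice $\ZZ^{D-1}+\ZZ v$, with diagonal entries $1/N$. Hence the cubes
\[
Q_l=2\pi\big(lv+[0,1/N)^{D-1}\big),\qquad l\in\ZZ/n\ZZ,
\]
tile $\TT^{D-1}$. Let $Q_l'$ be the closed cube concentric with $Q_l$ and $\sigma$ times as large. By rescaling a fixed bump function we obtain functions $g_l$, supported in the interior of $Q_l$ and equal to $1$ near $Q_l'$, with $\|g_l\|_{C^r}=O(N^r)$.

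On $B$ we use the coordinates
\[
t=\theta_0\in[0,2\pi),\qquad y=\vartheta-tv,\qquad\hat J=J+v\cdot(I-I^*).
\]
Away from $t=0$, the pairs $(\hat J,t)$ and $(I,y)$ are canonical, because
\[
J\,d\theta_0+I\cdot d\vartheta=(J+v\cdot I)\,dt+I\cdot dy .
\]
Along the flow of $\hat J$, the variable $y$ is constant during each turn of $\theta_0$. At the end of the turn it jumps from $Q_l$ to $Q_{l+1}$.

The set of \emph{regular} clock states is
\[
\Gamma=\Big\{\hat J\in\cJ,\quad|I-I^*|_\infty\le\sigma,\quad y\in\bigcup_lQ_l'\Big\}.
\]
For large $N$ it is contained in $B$, and
\begin{equation}\label{e=regular}
\operatorname{Leb}(B\setminus\Gamma)\le C(1-\sigma)+C/N,
\end{equation}
where $C$ depends only on $D$. We parametrize $\Gamma$ by $\hat J$, $I$, $y_0\in Q_0'$ and $\tau\in\RR/2\pi n\ZZ$, through $\theta_0=\tau$ and $\vartheta=y_0+\tau v$. Thus $\tau=2\pi l+t$ when $y\in Q_l'$.

\subsection{Construction of the interaction $\Phi$}
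Fix a length $L$ that occurs in $\cS$. A function $f(\hat J,z)$ is \emph{admissible} if:
\begin{itemize}
\item[--] in the general case, $f\in C_c^\infty(\cJ\times\Omega_L)$;
\item[--] in the nearest-neighbor case, $f$ depends only on $(\hat J,z_1)$ and belongs to $C_c^\infty(\cJ\times\Omega_1)$.
\end{itemize}
Take a countable $C^1$-dense set of admissible functions $f$. Take also a sequence of probability densities $b\in C_c^\infty(0,2\pi)$ whose supports tend to $0$. Multiply each product $b(t)f(\hat J,z)$ by a positive constant so that its $C^r$ norm is at most $1$. These functions, together with the zero function, are called \emph{pulses}. Fix a probability on this countable set that gives positive mass to every pulse. These choices do not depend on $N$.

Choose pulses $h_0,\dots,h_{n-1}$ independently with this law. In the general case we choose one such sequence for each $L$. In the nearest-neighbor case a single sequence serves for all $L$.

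Let $\sigma'=(1+\sigma)/2$. Let $\zeta(J,I)$ be a smooth function equal to $1$ near $B_{\sigma'}$ and supported in the interior of $B$. Let $\chi(I)$ be a smooth function equal to $1$ near $\{|I-I^*|_\infty\le\sigma\}$ and supported in $\{|I-I^*|_\infty<\sigma'\}$.

We obtain $\Phi$ by adding two kinds of terms to $\Psi$. The \emph{detuning term}, on a block $c$ of $k$ sites, is
\[
\zeta(c)\,v\cdot(I-I^*).
\]
In the general case there is a \emph{driving term} for each $L$, on $2k+L$ consecutive sites $(c,z,c')$:
\[
\varepsilon\,\zeta(c')\,\chi(I)\sum_{l\in\ZZ/n\ZZ}g_l(y)\,h_l(t,\hat J,z).
\]
Here $t,y,\hat J,I$ are the coordinates of $c$. In the nearest-neighbor case there is one driving term, on two sites $(c,z_1)$. It is given by the same formula without the factor $\zeta(c')$.

All these terms are smooth and compactly supported. For large $N$, we have $c\in B_{\sigma'}$ on the support of the driving terms. The $g_l$ have disjoint supports, and only finitely many lengths occur, independently of $N$. So by \eqref{e=scales},
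\begin{equation}\label{e=small}
\|\Phi-\Psi\|_r=O(N^{-1}+\varepsilon N^r)\to0,
\end{equation}
uniformly in the choice of the pulses.

\subsection{Dynamics of a segment}
Let $G'_{a,L}\subset G_{a,L}$ be the event that both clocks are regular.

\begin{lemma}\label{l=closed}
For large $N$, the set $G'_{a,L}$ is invariant under $F^t_\Phi$. On it, the left clock and the segment evolve autonomously in $\Gamma\times\Omega_L$, under the Hamiltonian
\[
H=\hat J+\tilde K_L(z)+\varepsilon h_l(t,\hat J,z),\qquad\tau=2\pi l+t .
\]
\end{lemma}

\begin{proof}
Suppose that a block $c$ is a clock. Every term of $\Psi$ that involves one of its sites vanishes there with its derivatives. Recall that clocks do not overlap, and that the pulses are supported on configurations $z$ without clocks (in the nearest-neighbor case, on $z_1\notin B$). So the only added terms that can act on $c$ are those in which it is the first block, or the last block $c'$.

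These terms vanish near $\partial B$. Hence a block in $\partial B$ follows the harmonic flow, which preserves $\partial B$, whatever the other sites do. By uniqueness of solutions, no block enters or leaves $B$. Thus the positions of the clocks never change.

Near a regular clock, $\zeta$, $\chi$ and the relevant $g_l$ are all equal to $1$. So the Hamiltonian does not depend on $(I,y)$ there, and $I$ and $y_0$ are constant in time. The variable $\hat J$ cannot leave $\cJ$, because the pulses vanish near the endpoints of $\cJ$. Therefore a regular clock remains regular.

On $G'_{a,L}$ we have $\zeta=1$ near both clocks. The terms that act on the left clock or on $z$ are then exactly those in $H$.
\end{proof}

Fix $(a,L)\in\cS$ and drop these indices. For $E\in\RR$, consider the bounded open set
\[
S_E=\{z\in\Omega_L:\ E-\tilde K(z)\in\cJ\}.
\]
For $\varepsilon<1$, the map $\hat J\mapsto\hat J+\varepsilon h(t,\hat J,z)$ is an increasing bijection of $\cJ$. So, for fixed $(I,y_0)$, the level $\{H=E\}$ is parametrized by $\tau$ and $z\in S_E$.

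On this level we use $\tau$ as the time variable, which is possible since $\dot\tau=1+O(\varepsilon)$. By isoenergetic reduction, $z$ then follows the time-dependent Hamiltonian $-\hat J(\tau,z)$. In particular its evolution preserves Lebesgue measure on $S_E$. Write $X_f$ for the Hamiltonian vector field of $f$. During a turn with pulse $h$,
\begin{equation}\label{e=reduced}
\frac{dz}{dt}=X_{\tilde K}+\varepsilon X_{\tilde h_t}+O(\varepsilon^2),\qquad\text{where }\tilde h_t(z)=h(t,E-\tilde K(z),z).
\end{equation}
Let $T_h\colon S_E\to S_E$ be the map given by one such turn, and let $T^t$ be the flow of $\tilde K$ on $S_E$. Define
\[
\bar\eta(z)=\frac1{2\pi}\int_0^{2\pi}\eta(E,T^tz)\,dt,\qquad
A_{n,E}=\frac1n\sum_{l=0}^{n-1}\bar\eta\circ T_{h_{l-1}}\circ\dots\circ T_{h_0}.
\]

\subsection{The pulses reach all directions}

\begin{lemma}\label{l=const}
Let $u\in L^2(S_E)$. Suppose that $X_{\tilde f}\,u=0$ in the sense of distributions for every admissible $f$, where $\tilde f(z)=f(E-\tilde K(z),z)$. Then $u$ is locally constant.
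\end{lemma}

\begin{proof}
In the general case, an admissible function can agree with any given coordinate of $z$ near a given point. So all the derivatives of $u$ vanish.

In the nearest-neighbor case, an admissible function can agree near a given point with $\hat J$, or with any coordinate of $z_1$. Hence $X_{\tilde K}u=0$ and $\nabla_{z_1}u=0$.

Suppose that $\nabla_{z_i}u=0$ for all $i\le j$, where $j<L$. Iterated commutators of $X_{\tilde K}$ with the derivatives in $z_j$ also annihilate $u$. These commutators are the Hamiltonian fields of the functions $\partial_{z_j}^\alpha\tilde K$, $|\alpha|\ge1$, which do not depend on the sites beyond $z_{j+1}$. So the $z_{j+1}$-components of these fields annihilate $u$. By Lemma~\ref{l=nondeg}(2), those components span $\RR^{2m}$ at every point of $S_E$. Thus $\nabla_{z_{j+1}}u=0$, and the lemma follows by induction.
\end{proof}

\subsection{Averaging over the pulses}
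We now write $\EE$ for the expectation over $h_0,\dots,h_{n-1}$.

\begin{lemma}\label{l=random}
For every $E$, we have $\EE\|A_{n,E}\|^2_{L^2(S_E)}\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
We may assume that $S_E\neq\emptyset$, and we normalize its Lebesgue measure. Let $Z_0$ be uniform in $S_E$ and independent of the pulses, and put $Z_{l+1}=T_{h_l}Z_l$. This is a stationary Markov chain, with transition operator $Pu=\EE(u\circ T_{h_0})$. Let
\[
u_n=\frac1n\sum_{j\ge0}\Big(1-\frac1n\Big)^jP^j\bar\eta,\qquad\kappa_n=\langle\bar\eta,u_n\rangle .
\]
Then $\|u_n\|_2\le\|\bar\eta\|_2$, and
\begin{equation}\label{e=resolvent}
\bar\eta=u_n+(n-1)(u_n-Pu_n).
\end{equation}
Pairing this identity with $u_n$ gives
\begin{equation}\label{e=dirichlet}
\kappa_n=\|u_n\|_2^2+\frac{n-1}2\,\EE\|u_n\circ T_{h_0}-u_n\|_2^2 .
\end{equation}

\emph{Step 1: it suffices to show that $\kappa_n\to0$.} We have
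\[
\sum_{l=0}^{n-1}(u_n-Pu_n)(Z_l)=u_n(Z_0)-u_n(Z_n)+\sum_{l=0}^{n-1}\big(u_n(Z_{l+1})-Pu_n(Z_l)\big).
\]
The terms of the last sum are martingale differences. By \eqref{e=dirichlet}, each has variance at most $2\kappa_n/(n-1)$, and $\|u_n\|_2^2\le\kappa_n$. So \eqref{e=resolvent} yields
\[
\big(\EE\|A_{n,E}\|_2^2\big)^{1/2}\le3\|u_n\|_2+\sqrt{2\kappa_n}\le5\sqrt{\kappa_n}.
\]

\emph{Step 2: every weak limit point $u$ of $(u_n)$ is locally constant.} Fix a pulse $h$. Both $h$ and the zero pulse have positive probability, independent of $N$, and $\kappa_n$ is bounded. By \eqref{e=dirichlet} and \eqref{e=scales},
\[
\|u_n\circ T_h-u_n\|_2+\|u_n\circ T^{2\pi}-u_n\|_2=O(n^{-1/2})=o(\varepsilon).
\]
The map $R_h=T^{-2\pi}\circ T_h$ preserves volume, so it follows that $\|u_n\circ R_h-u_n\|_2=o(\varepsilon)$. By \eqref{e=reduced}, uniformly on $S_E$,
\[
R_h=\operatorname{id}+\varepsilon Y_h+O(\varepsilon^2),\qquad Y_h=\int_0^{2\pi}(T^t)^*X_{\tilde h_t}\,dt .
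\]
The field $Y_h$ does not depend on $N$. For $\psi\in C_c^\infty(S_E)$ we obtain
\[
o(\varepsilon)=\langle u_n\circ R_h-u_n,\psi\rangle=\langle u_n,\psi\circ R_h^{-1}-\psi\rangle=-\varepsilon\langle u_n,Y_h\psi\rangle+O(\varepsilon^2).
\]
Hence $\langle u,Y_h\psi\rangle=0$ for every pulse $h$.

This identity is linear in $h$, so it holds for the products $b(t)f(\hat J,z)$. Letting the support of $b$ tend to $0$ gives $\langle u,X_{\tilde f}\psi\rangle=0$. By $C^1$-density, this holds for all admissible $f$. Hamiltonian fields are divergence free, so Lemma~\ref{l=const} shows that $u$ is locally constant.

\emph{Step 3: conclusion.} A locally constant function $u$ is invariant under $T^t$. Moreover $\xi(E,\cdot)$ has compact support in $S_E$. Therefore
\[
\langle\bar\eta,u\rangle=\langle\operatorname{div}_z\xi(E,\cdot),u\rangle=0 .
\]
This holds for every weak limit point of the bounded sequence $(u_n)$, so $\kappa_n\to0$.
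\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{p=stir}}
The functions $A_{n,E}$ are uniformly bounded, and they vanish for $E$ outside a bounded interval. By Lemma~\ref{l=random} and dominated convergence, the quantity
\[
\Delta_N=\sum_{(a,L)\in\cS}\int_\RR\int_{S_E}|A_{n,E}(z)|\,dz\,dE
\]
satisfies $\EE\Delta_N\to0$. For each $N$, fix pulses such that $\Delta_N\le\EE\Delta_N$. This determines $\Phi$, independently of $\beta$.

Let $\eta^*$ be the Birkhoff average of $\eta(H,z)$ for the flow of $H$ on $\Gamma\times\Omega_L$. It vanishes unless $H$ lies in a fixed bounded interval. Consider an orbit in $\{H=E\}$ that passes through $z^0$ at $\tau=0$. We have $\dot\tau=1+O(\varepsilon)$. During each turn the orbit stays within $O(\varepsilon)$ of an orbit of $T^t$, uniformly in the pulse. Hence
\[
|\eta^*|\le|A^*_{n,E}(z^0)|+O(\varepsilon),
\]
where $A^*_{n,E}$ is the Birkhoff average of $A_{n,E}$ under $T_{h_{n-1}}\circ\dots\circ T_{h_0}$. This map preserves volume, so $\|A^*_{n,E}\|_{L^1}\le\|A_{n,E}\|_{L^1}$.

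We integrate this bound in the coordinates $(E,\tau,z,I,y_0)$, in which Lebesgue measure has density at most $2$. The variable $\tau$ ranges over a circle of length $2\pi n$, and $y_0$ over a cube of volume at most $(2\pi)^{D-1}/n$. For fixed $\tau$, the map $z\mapsto z^0$ preserves volume. Therefore
\[
\int_{\Gamma\times\Omega_L}|\eta^*|\,d\operatorname{Leb}=O(\Delta_N+\varepsilon).
\]

Write $\mu=\mu_{\beta,\Phi}$ and $\Pi=\Pi_{\beta,\Phi}$, and assume that $\|\Phi-\Phi^0\|_r\le1$. On the finitely many sites involved in $\Theta$, the marginals of $\mu$ have bounded Lebesgue densities, uniformly in $\Phi$ and in $\beta\in\cB$. Put
\[
\Theta'=\sum_{(a,L)\in\cS}\one_{G'_{a,L}}\,\eta_{a,L}(H,z).
\]
By Lemma~\ref{l=closed}, $\Pi\Theta'=\sum\one_{G'_{a,L}}\eta^*_{a,L}$. Thus
\[
\|\Pi\Theta'\|_{L^1(\mu)}=O(\Delta_N+\varepsilon).
\]
On $G'_{a,L}$, the difference between $H$ and $J+K_L(z)$ is at most a constant times $\varepsilon+1/N+\|\Psi-\Phi^0\|_r$. The functions $\eta_{a,L}$ are bounded and Lipschitz. Using \eqref{e=regular}, we get
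\[
\|\Theta-\Theta'\|_{L^1(\mu)}\le C\big(1-\sigma+\|\Psi-\Phi^0\|_r+\varepsilon+1/N\big),
\]
where $C$ does not depend on $\sigma$, $\Psi$, $N$ or $\beta\in\cB$.

Now choose $\sigma$ close to $1$, then $\Psi$ close to $\Phi^0$, and finally $N$ large. The last two estimates give $\|\Pi\Theta\|_{L^1(\mu)}<\delta$ for all $\beta\in\cB$. By \eqref{e=small}, $\|\Phi-\Phi^0\|_r$ is as small as we wish. In the nearest-neighbor case, all the added terms involve at most two consecutive sites, so $\Phi\in\cN^r$.\qed

\end{document}
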